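# Doubly exponential torsion in the intersection cohomology of Schubert varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Williamson proved that torsion in the local intersection cohomology of Schubert varieties for $GL_n$ grows at least exponentially in $n$. We show that it grows doubly exponentially: the largest order of a torsion element lies between $\exp(n^{cn})$ and $\exp(\exp(Cn^2))$. We also show that every prime $p\le n^{cn}$ occurs. Hence Lusztig's character formula for $SL_n$ fails in every characteristic $n<p\le n^{cn}$, and no exponential lower bound on $p$ can guarantee it. A Mersenne prime $p$ already occurs in rank $o(\log\log p)$.

## 1. Introduction

Let $G=GL_n(\mathbb C)$ and let $B$ be the group of upper triangular matrices. For $w\in S_n$, let $IC_w$ be the integral intersection cohomology complex of the Schubert variety $\overline{BwB/B}$. Let $t_n$ be the least positive integer that kills the torsion in the cohomology of all stalks and costalks of all the $IC_w$. Note that $t_n\mid t_{n+1}$. The prime factors of $t_n$ are the *torsion primes* of $GL_n$.

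A prime $p$ is a torsion prime exactly when the $p$-canonical basis of $S_n$ differs from the Kazhdan–Lusztig basis [WB, §3]. By a theorem of Soergel, Lusztig's character formula for $SL_n$ fails at every torsion prime $p>n$; see [So] and [W1, §7].

### Previous results

Braden found that $2\mid t_8$ [WB, Appendix], and Polo showed that $p\mid t_{4p}$ (see [W1]). Williamson, in an appendix written with Kontorovich and McNamara, proved that the largest torsion prime grows at least exponentially in $n$ [W1]. A geometric proof is in [W2]. The examples behind that bound are entries of products of $O(n)$ fixed matrices, so they have size $e^{O(n)}$.

To my knowledge, this is the best published lower bound, both for the primes and for the order of the torsion. It is the bound quoted by Baine and Tubbenhauer [BT], who show that for fixed $p$ almost every $IC_w$ has $p$-torsion as $n\to\infty$. In the other direction, Fiebig [F] gave an explicit but enormous upper bound on the primes at which Lusztig's formula fails.

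### New results

**Theorem 1.** *There is $c>0$ such that the following holds for all sufficiently large $n$, with $M=\lfloor n^{cn}\rfloor$.*

*(a) For every prime $p\le M$, some stalk or costalk of some $IC_w$, $w\in S_n$, has a cohomology class of order $p^M$. In particular, every prime $p\le M$ is a torsion prime of $GL_n$.*

*(b) For $2\le m\le M$, every prime factor of $2^m-1$ is a torsion prime of $GL_n$.*

**Theorem 2.** *There is $C$ such that $t_n\le\exp(\exp(Cn^2))$ for all $n$.*

**Corollary 3.**

*(i) For large $n$, Lusztig's character formula for $SL_n$ fails in every characteristic $p$ with $n<p\le n^{cn}$.*

*(ii) For every large prime $p$, the James conjecture fails in characteristic $p$ for a symmetric group of degree $O\big(p(\log p/\log\log p)^2\big)$.*

*(iii) If there are infinitely many Mersenne primes, then for infinitely many $n$ Lusztig's formula for $SL_n$ fails at a prime $p\ge 2^{n^{cn/2}}$.*

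*Proof.* Part (i) follows from Theorem 1(a) and Soergel's theorem. By [W1, §8], a torsion prime $p>\binom n2$ gives a counterexample to the James conjecture in degree $p\binom n2$. This gives (ii). For (iii), apply Theorem 1(b) to $p=2^m-1$, with the least $n$ such that $M\ge m$. ∎

A gap remains between the bounds $n\log n$ and $n^2$ for $\log\log t_n$. Doubly exponential growth is unconditional for the order of the torsion, but conditional for the largest prime. I have not tried to optimise $c$.

### Method

Shchigolev [Sh] studies embeddings between Bott–Samelson varieties that insert fixed letters into a gallery, where an inserted letter may be a reflection as well as the identity. We build embeddings of this kind whose image is an entire fibre of a Bott–Samelson map. As in [W2], the intersection form of a smooth fibre is given by an Euler class. The forms in [W2] are $1\times1$ matrices, whereas ours are very large.

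The proof of Theorem 1 has four steps.

1. We construct graphs with $O(\log m)$ vertices whose associated rings have torsion of order $2^m-1$, and similar graphs for prime powers (§2).
2. We pack such a graph, with up to a constant times $n\log n$ vertices, into a wiring diagram with $n$ strands (§3). The factor $\log n$ is suggested by the arrangements of $n$ curves with about $n\log n$ tangencies due to Pach and Sharir [PS]; see also [AK].
3. We identify the ring with a summand of the cokernel of an intersection form (§4).
4. We compare that cokernel with the stalks and costalks of the $IC_w$ (§5).

Theorem 2 is proved in §6. All implied constants are absolute.

## 2. Networks with large torsion

A *network* is a finite simple graph $\Gamma$ in which each vertex $v$ has a *size* $d_v\in\{2,3\}$, and no two vertices of size 3 are adjacent. Put
$$R_\Gamma=\mathbb Z[h_v:v\in\Gamma]/(h_v^{d_v}),\qquad e_\Gamma=\prod_{\text{edges }vv'}(h_v+h_{v'}),\qquad A_\Gamma=R_\Gamma/(e_\Gamma).$$
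We regard $A_\Gamma$ as an abelian group. The network has *bandwidth at most $\kappa$* if its vertices can be numbered consecutively so that adjacent vertices have numbers differing by at most $\kappa$.

**Proposition 4.** *There is an absolute constant $\kappa$ such that, for every prime $p$ and every $m\ge2$, there are networks of bandwidth at most $\kappa$ as follows:*

*(a) one with $O(\log p+\log m)$ vertices such that $A_\Gamma$ has an element of order $p^m$;*

*(b) one with $O(\log m)$ vertices such that $A_\Gamma$ has an element of order $2^m-1$.*

### 2.1. Summands of matrices

For matrices over a commutative ring, write $F\succeq F'$ if invertible row and column operations turn $F$ into a block diagonal matrix having $F'$ as a block. Then $\operatorname{coker}F'$ is a direct summand of $\operatorname{coker}F$. We will often use
$$\begin{pmatrix}F&FC\\ C'F&*\end{pmatrix}\succeq F. \tag{1}$$

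To *hide* a variable $h$ in a matrix over $R[h]/(h^d)$ is to regard the matrix as a map of free $R$-modules. This does not change its cokernel. The relation $\succeq$ is transitive. It is preserved by extension of scalars, by Kronecker products, and by hiding.

Taking the coefficient of the top monomial in the hidden variables gives a perfect pairing. We may therefore compute a hidden matrix as a Gram matrix. For example, if $u^2=0$, then
$$\text{hiding }u\text{ in }F_0+uF_1\text{ gives }\begin{pmatrix}F_1&F_0\\F_0&0\end{pmatrix}. \tag{2}$$

**Lemma 5.** *If $\Gamma'$ is obtained from $\Gamma$ by adding isolated vertices and subdividing edges by vertices of size 2, then $A_\Gamma$ is a direct summand of $A_{\Gamma'}$.*

*Proof.* An isolated vertex replaces $A_\Gamma$ by several copies of itself. An edge contributes a factor $h+h'$, where we may assume $h'^2=0$. Subdividing replaces this factor by
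$$(h+u)(u+h')=u(h+h')+(h+h')h'.$$
Hide $u$ and apply (2) and (1). ∎

In the rest of this section we work over $\Lambda=\mathbb Z[1/2]$, and all variables other than $h$ and the $h_v$ have square zero. Put
$$J=\begin{pmatrix}1&1\\1&1\end{pmatrix},\qquad E_1=\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad E_2=\begin{pmatrix}0&0\\0&1\end{pmatrix}.$$

**Lemma 6.** *(i) If $h^3=0$, then after hiding $h$,*
$$(h+u_1)(h+u_2)(h+u_3)\succeq u_1+u_2+u_3.$$

*(ii) After hiding $a,a',b,b'$,*
$$(a+a'+s)(a+b+t)(a'+b'+t)(b+b'+r)\ \succeq\ T:=rsJ+2stE_1+2rtE_2.$$

*Proof.* (i) The product is $e_1h^2+e_2h+e_3$, where $e_i$ is the $i$th elementary symmetric function of $u_1,u_2,u_3$. Its Gram matrix in the basis $1,h,h^2$ is symmetric, with first row
$$(e_1,e_2,e_3)=e_1\cdot(1,\ e_1/2,\ u_1u_2).$$
Apply (1).

(ii) Let $g$ be the product, and let $\langle x,y\rangle$ be the coefficient of $aa'bb'$ in $gxy$. The involution $a\leftrightarrow a'$, $b\leftrightarrow b'$ preserves this form, so the anti-invariant part is an orthogonal summand. That part has a homogeneous basis of degrees $1,1,2,2,3,3$, beginning with $a-a'$ and $b-b'$. Direct expansion gives
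$$\langle a,a'\rangle=rs+2st,\qquad \langle b,b'\rangle=rs+2rt,$$
$$\langle a,b\rangle=rt+st,\qquad \langle a,b'\rangle=rs+rt+st.$$
So the Gram matrix of $a-a',\,b-b'$ is $-2T$.

Elements of degrees $i$ and $j$ pair to a homogeneous polynomial of degree $i+j$ in $r,s,t$. Hence all other entries in the first two rows and columns are multiples of $rst$. Since $(r+s)T=2rst\,I$, we can apply (1). ∎

### 2.2. Pencils

A *pencil* is a tuple $\mathbf Q=(Q_1,\dots,Q_k)$ of symmetric integer matrices of the same size. Put
$$[\mathbf Q]=\sum_{j=1}^kQ_j\prod_{i\ne j}u_i .$$
A network $\Gamma$ *realises* $\mathbf Q$ if it has $k$ distinguished vertices of size 2, with variables $u_1,\dots,u_k$, such that $e_\Gamma\succeq[\mathbf Q]$ after all other variables are hidden. The distinguished vertices are called *ports*, and we may reorder them freely. A single vertex of size 2 realises the pencil $(1)$.

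**Lemma 7.** *Suppose $\Gamma$ realises $\mathbf Q$. Each of the following operations on $\mathbf Q$ can be realised by adding at most ten vertices, together with edges that join a new vertex to a new vertex or to a port.*

- *Append: append $Q_i$, or $Q_i+Q_j$ with $i\ne j$.*
- *Delete: delete $Q_k$, provided that $Q_k=\sum_{j<k}Q_jC_j$ for matrices $C_j$ over $\Lambda$.*
- *Expand: replace $\mathbf Q$ by*
$$\mathbf Q'=(J\otimes Q_1,\ \dots,\ J\otimes Q_{k-1},\ 2E_1\otimes Q_k,\ 2E_2\otimes Q_k).$$

*Proof.* A new edge multiplies $e_\Gamma$ by a sum of two variables. By Lemma 6(i), a new vertex of size 3 lets us multiply by a sum of three variables, up to $\succeq$.

To append, introduce a new port $v$ and multiply $[\mathbf Q]$ by $v+u_i$ or by $v+u_i+u_j$. The product is exactly the matrix of the longer pencil.

For the other two operations, write
$$[\mathbf Q]=u_k[\mathbf Q^-]+\omega Q_k,\qquad \mathbf Q^-=(Q_1,\dots,Q_{k-1}),\qquad\omega=u_1\cdots u_{k-1}.$$

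To delete, hide $u_k$. We have $\omega Q_k=[\mathbf Q^-]\sum_{j<k}u_jC_j$. So (2), symmetry and (1) give the summand $[\mathbf Q^-]$.

To expand, use Lemma 6(ii) with $t=u_k$. This takes six new vertices of size 2 and four of size 3, and yields
$$T\otimes[\mathbf Q]=u_k[\mathbf Q']+rs\omega\,J\otimes Q_k,$$
where the ports of $\mathbf Q'$ are $u_1,\dots,u_{k-1},r,s$. The last term equals $[\mathbf Q']\cdot\frac12(r+s)(J\otimes I)$. Hide $u_k$ and conclude as before. ∎

### 2.3. Repeated squaring

For a triple $\mathbf Q=(Q_1,Q_2,Q_3)$ and an integer $z\ge1$, put $x=z+1$, $y=z-1$ and
$$\mathbf Q(z)=x^2Q_1+xyQ_2+y^2Q_3.$$
Define two operations on triples:
$$\mathsf D\mathbf Q=(9Q_1+3Q_2+Q_3,\ \ 6Q_1+10Q_2+6Q_3,\ \ Q_1+3Q_2+9Q_3),$$
$$\mathsf S\mathbf Q=(J\otimes Q_1+4E_1\otimes Q_3,\ \ 2J\otimes Q_2,\ \ J\otimes Q_1+4E_2\otimes Q_3).$$

Each is a composite of boundedly many operations from Lemma 7. For $\mathsf D$, append the new entries and delete all the others. The deletions are allowed because the coefficient matrix has determinant $2^9$.

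For $\mathsf S$, first expand, then append the new entries and delete the others. To justify the deletions, note that
$$(J\otimes Q_1+4E_1\otimes Q_3)\left(\begin{pmatrix}0&0\\1&1\end{pmatrix}\otimes I\right)=J\otimes Q_1.$$
Hence the right ideal generated over $\Lambda$ by the new entries contains $J\otimes Q_1$, $J\otimes Q_2$, $E_1\otimes Q_3$ and $E_2\otimes Q_3$.

Since $2(2z+1)=3x+y$ and $2(2z-1)=x+3y$, we have
$$(\mathsf D\mathbf Q)(z)=4\,\mathbf Q(2z). \tag{3}$$
Next,
$$(\mathsf S\mathbf Q)(z)=J\otimes\big((x^2+y^2)Q_1+2xyQ_2\big)+4\operatorname{diag}(x^2,y^2)\otimes Q_3 .$$
Since $x^2+y^2=2(z^2+1)$ and $xy=z^2-1$, every vector $\xi$ satisfies
$$(\mathsf S\mathbf Q)(z)\left(\binom{y^2}{x^2}\otimes\xi\right)=4\binom11\otimes\mathbf Q(z^2)\xi. \tag{4}$$

*Proof of Proposition 4.* Start with the triple of $1\times1$ matrices $\mathbf q=(1,4,3)$. It is realisable by Lemma 7, and $\mathbf q(z)=4z(2z-1)$. Let $\mathbf Q=\mathsf O_k\cdots\mathsf O_1\mathbf q$, where each $\mathsf O_i$ is $\mathsf D$ or $\mathsf S$. Fix an integer $z\ge1$.

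*The network.* Realise $\mathbf Q$ in $O(k+1)$ operations. Then append $\mathbf Q(z)$ by binary doubling and addition, keeping $Q_1,Q_2,Q_3$ and deleting partial sums that are no longer needed. This takes $O(\log(z+1))$ operations. Append a second copy of $\mathbf Q(z)$.

The number of ports stays bounded throughout. After every operation, renew each port by appending a copy of its matrix and deleting the original. If we number the vertices in order of creation, the bandwidth is then bounded by an absolute constant.

Finally, join the two ports carrying $\mathbf Q(z)$ by an edge. This turns the matrix of the pencil into $2\mathbf Q(z)$ times the product of all port variables. After hiding everything we get $e_\Gamma\succeq\mathbf Q(z)$. The network $\Gamma$ has $O(k+\log(z+1))$ vertices.

*The torsion.* Both $\mathsf D$ and $\mathsf S$ preserve the property that $Q_1,Q_3$ are positive definite and $Q_2$ is positive semidefinite. So $\mathbf Q(z)$ is positive definite, and in particular injective.

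Let $\sigma_i(z)=2z$ if $\mathsf O_i=\mathsf D$, and $\sigma_i(z)=z^2$ if $\mathsf O_i=\mathsf S$. Put $z'=\sigma_1\circ\dots\circ\sigma_k(z)$. By (3) and (4),
$$\mathbf Q(z)\,\xi=N\mathbf 1,\qquad N=4^{k+1}z'(2z'-1).$$
Here $\mathbf 1$ is the all-ones vector, and $\xi$ is a tensor product of vectors $\big((\zeta-1)^2,(\zeta+1)^2\big)$ for intermediate values $\zeta$ of the iteration. The entries of $\xi$ generate the unit ideal of $\Lambda$.

If $j\mathbf 1=\mathbf Q(z)\eta$, then injectivity gives $j\xi=N\eta$, so $N\mid j$ in $\Lambda$. Thus $\mathbf 1$ generates a copy of $\Lambda/N\Lambda$ in $\operatorname{coker}\mathbf Q(z)$. It follows that $A_\Gamma$ has an element whose order is the odd part of $N$.

For (b), take $z=1$ and reach $z'=2^{m-1}$ by $O(\log m)$ doublings and squarings. For (a) with $p$ odd, take $z=p$ and use $k=\lceil\log_2m\rceil$ squarings, so that $z'=p^{2^k}$.

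It remains to prove (a) for $p=2$. Take $z=2$ and $k$ squarings. The entries of $\xi$ are then odd, so the order of $\mathbf 1$ in the cokernel over $\mathbb Z$ is divisible by $2^{2^k}$.

Each of the $O(k)$ relations $\succeq$ used above is between matrices with integer coefficients. Each is effected by base changes which, together with their inverses, have denominators dividing a fixed power of 2. Clearing denominators gives homomorphisms
$$\operatorname{coker}_{\mathbb Z}\mathbf Q(2)\longrightarrow A_\Gamma\longrightarrow\operatorname{coker}_{\mathbb Z}\mathbf Q(2)$$
whose composite is multiplication by $2^{O(k)}$. So $A_\Gamma$ has an element of order $2^{2^k-O(k)}$, and some $k=O(\log m)$ suffices. ∎

## 3. Packing a network into a wiring diagram

### 3.1. Schedules

A *block* is a symbol $b$ with a size $d_b\in\{2,3\}$. A *list* is a finite sequence of distinct blocks. A *schedule* consists of an initial list and a sequence of moves of three kinds:

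- *reset* a block;
- *touch* two adjacent blocks;
- *cross* two adjacent blocks.

A crossing interchanges the two blocks, and the other moves leave the list unchanged. The *rank* of the schedule is the sum of the sizes of its blocks.

We define *admissible* schedules recursively. A schedule with no moves is admissible, and resets may be prefixed to any admissible schedule. Now let $\mathcal X,\mathcal Y$ be admissible schedules on disjoint sets of blocks. In a list made of these blocks, a *corner* is an $\mathcal X$-block followed immediately by a $\mathcal Y$-block. The following two schedules are admissible.

- **Split.** Start with any shuffle of the two initial lists. Touch some of its corners, once each. Move the $\mathcal Y$-blocks to the right end, crossing each of them once with each $\mathcal X$-block to its right. Then run $\mathcal X$ and $\mathcal Y$.
- **Merge.** Start with the initial list of $\mathcal X$ followed by that of $\mathcal Y$. Run $\mathcal X$ and $\mathcal Y$. Move $\mathcal Y$-blocks leftwards across $\mathcal X$-blocks to reach any shuffle of the two final lists. Touch some of its corners, once each.

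By induction, any two blocks in an admissible schedule cross at most once and touch at most once.

Let the rank be $n$. A list determines a *colouring* of the positions $1,\dots,n$: write each block $b$ out $d_b$ times. A schedule determines a sequence of *letters* $I_1,\dots,I_\ell\subset\{1,\dots,n-1\}$ and of colourings $c_0,\dots,c_\ell$, as follows.

- A reset of the block in positions $j+1,\dots,j+d$ gives the letter $\{j+1,\dots,j+d-1\}$. The colouring is unchanged.
- A touch between positions $j$ and $j+1$ gives the letter $\{j\}$. The colouring is unchanged.
- A crossing of $b$ and $b'$ gives $d_bd_{b'}$ singleton letters, forming a reduced word for the interchange of the two blocks. Each such letter $\{j\}$ swaps the colours in positions $j$ and $j+1$.

Let $W_I\subset S_n$ be generated by the transpositions $(j,j+1)$ with $j\in I$. It acts on colourings on the right, by permuting positions.

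**Lemma 8 (rigidity).** *Let the schedule be admissible. Suppose that colourings $c'_0,\dots,c'_\ell$ satisfy $c'_0=c_0$, $c'_\ell=c_\ell$, and $c'_t\in c'_{t-1}W_{I_t}$ for all $t$. Then $c'_t=c_t$ for all $t$.*

*Proof.* We use induction on the construction of the schedule. Initial resets cannot change the colouring. For Split and Merge, call a pair of positions an *inversion* if the left one has a colour from $\mathcal Y$ and the right one has a colour from $\mathcal X$.

Consider Split, and let $m$ be the number of inversions of $c_0$. The initial touches act on disjoint pairs of positions. Each of them either does nothing or creates an inversion. They are followed by exactly $m$ crossing letters, each of which removes at most one inversion.

After these letters no inversion can remain, because the later letters do not mix the two parts and $c_\ell$ has no inversion. Hence every initial touch does nothing, and each of the $m$ crossing letters swaps. Now apply the induction hypothesis to $\mathcal X$ and $\mathcal Y$.

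For Merge, read the same argument backwards from $c_\ell$. ∎

From now on, we consider only schedules in which each block is reset before its first touch, and the right-hand block of each touch has size 2. Such an admissible schedule has a *network*. It has one vertex for each reset, with the size of the block that is reset. It has one edge for each touch, joining the most recent resets of the two blocks.

### 3.2. The packing theorem

A block may be reset many times, so the network can have many more vertices than the rank.

**Proposition 9.** *For each $\kappa$ there is $c_\kappa>0$ with the following property for all large $n$. Let $\Gamma$ be a network of bandwidth at most $\kappa$ with at most $c_\kappa n\log n$ vertices. Then there is an admissible schedule of rank at most $n$ whose network is obtained from $\Gamma$ by adding isolated vertices and subdividing each edge by two vertices of size 2.*

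*Proof.* **Step 1: fans.** Take a list indexed by consecutive integers, a modulus $q$, and a residue $r$. For $\delta=1,\dots,q-1$ in turn, use Split to move the residue class $r+\delta$ to the right of the classes not yet moved.

Just before that move, every pair $(i,i+\delta)$ with $i\equiv r\pmod q$ is a corner. We may therefore touch any collection of such pairs. At the end, the $q$ residue classes are separate lists, on which we may run arbitrary admissible schedules. Call this procedure a *$(q,r)$-fan*.

**Step 2: one round.** Fix a power of two $q\ge3\kappa+3$, and put $L=4q^2$ and $D=Lq$. Call a list $b_0,\dots,b_{N-1}$ *standard* if $b_i$ has size 3 exactly when $3\mid i$.

Let $\Delta$ be a network with vertices $0,\dots,s-1$, where $s=\lfloor N/(3L)\rfloor$, and with bandwidth at most $\kappa$ in this numbering. We produce its subdivision from a standard list of length $N$.

Put $\pi(v)=3v$ if $d_v=3$, and $\pi(v)=3v+1$ if $d_v=2$. Represent $v$ by the block $b_{L\pi(v)}$, which has size $d_v$.

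To each pair $(r,\delta)$ with $0\le r<q$ and $0<\delta<q$, assign three consecutive integers in $[1,L-1]$, using disjoint triples for different pairs. An edge $vv'$ with $v<v'$ determines the pair
$$r=\pi(v)\bmod q,\qquad\delta=\pi(v')-\pi(v).$$
Choose $k$ in the triple of this pair so that neither $L\pi(v)+k$ nor $L\pi(v')+k$ is divisible by 3. Represent the edge by the path
$$b_{L\pi(v)},\quad b_{L\pi(v)+k},\quad b_{L\pi(v')+k},\quad b_{L\pi(v')}.$$
The two middle blocks have size 2. Different edges use different middle blocks, because $k$ determines $(r,\delta)$, and then either endpoint determines the edge.

Now make the following moves.

1. Reset all representing blocks and all middle blocks.
2. Perform an $(L,0)$-fan, touching the first and last pair of each path.
3. On each resulting list $(b_{Lj+k})_j$, indexed by $j$, perform a $(q,r)$-fan, touching the middle pairs of the paths. Here $r$ comes from the pair to which $k$ is assigned, and $r=0$ if $k$ is unassigned.

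This produces the subdivision of $\Delta$. It leaves $D$ separate lists, namely the residue classes modulo $D$.

From each of these lists, set aside the first and last blocks. Then set aside at most two more blocks from the front, so that the remaining list begins with a block of size 3. Setting blocks aside is an instance of Split with no touches or crossings. Since $3\nmid D$, we are left with $D$ standard lists, each of length at least $N/D-5$.

The blocks representing the first $\kappa$ vertices of $\Delta$ have indices less than $D$. Those representing the last $\kappa$ vertices have indices at least $N-D$. All of these blocks have therefore been set aside, and they will never be reset again.

**Step 3: recursion.** Start with a standard list of length $N=\lfloor n/4\rfloor$. Perform a round on it, then on each of the resulting lists, and so on, at depths $t=0,\dots,\lfloor\log_D\sqrt N\rfloor$. There are at most $2\sqrt N$ rounds in all.

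At depth $t$ there are $D^t$ lists, each of length at least $N/D^t-10$. For large $N$, the rounds at this depth together accommodate at least
$$\frac{N-10D^t}{3L}-D^t\ \ge\ \frac N{4L}$$
vertices. So the total capacity is at least $N\log N/(8L\log D)$. This is at least $c_\kappa n\log n$ for a suitable $c_\kappa>0$.

Pad $\Gamma$ with isolated vertices up to the total capacity. Cut its numbered vertex set into consecutive intervals, one of the required length for each round. In each round, use the network induced on the corresponding interval.

**Step 4: the remaining edges.** At most $2\kappa^2\sqrt N$ edges join different intervals. Their endpoints are among the first or last $\kappa$ vertices of their intervals, so the representing blocks have not been reset again.

Add these edges one at a time by Merge. Let $\mathcal X$ be the schedule built so far. Let $\mathcal Y$ consist of two new blocks of size 2, which are reset and then touch each other. Shuffle them into the positions immediately to the right of the two representing blocks, and touch both corners. This creates the subdivided edge.

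The final rank is at most $3N+8\kappa^2\sqrt N\le n$. ∎

## 4. The Bott–Samelson fibre

Let $P\supset B$ be a parabolic subgroup. All complexes on $G/P$ will be constructible with respect to the Schubert cells. For a complex $K$ and a cell $i:C\hookrightarrow G/P$, put
$$\Phi_C(K)=\operatorname{coker}\big(H^*(C,i^!K)\to H^*(C,i^*K)\big).$$
This is an additive functor of $K$. When $K$ is the direct image of the constant sheaf under a proper map from a smooth variety, the map above is the intersection form of [JMW, §3].

Call $K$ *even* if, for every cell, both $i^*K$ and $i^!K$ are direct sums of even shifts of the constant sheaf $\mathbb Z$.

**Proposition 10.** *Let $\Gamma$ be the network of an admissible schedule of rank $n$. There are a parabolic subgroup $P\subset GL_n(\mathbb C)$, an even complex $K$ on $G/P$, and a cell $C$, such that $A_\Gamma$ is a direct summand of $\Phi_C(K)$.*

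*Proof.* Write $\mathbb C^n=\bigoplus_bV_b$, where the $V_b$ are consecutive coordinate subspaces of dimensions $d_b$, in the order of the initial list. Let $Y$ be the variety of sequences of complete flags $(E^0,\dots,E^\ell)$ such that $E^0$ is the standard flag and
$$E^t_j=E^{t-1}_j\quad\text{for }j\notin I_t.$$
This is a generalised Bott–Samelson variety. It is a tower of flag bundles, so it is smooth and projective.

Let $P$ correspond to the block sizes of the final list. Let $f:Y\to G/P$ send a sequence to the partial flag underlying $E^\ell$. This map is $B$-equivariant. Put $K=Rf_*\mathbb Z$. Over any field, the corresponding direct image has stalks and costalks in even degrees [JMW, §4.1]. By universal coefficients, $K$ is even.

Let $x\in G/P$ be the flag of partial sums of the $V_b$ in their final order. Put $C=Bx$ and $F=f^{-1}(x)$. Any two blocks cross at most once, so $\dim C$ is the number of crossing letters.

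*The fibre.* Let $\mathbb C^*$ act on the $V_b$ by pairwise distinct characters. This action preserves $F$. A fixed complete flag is the same thing as a colouring together with a complete flag in each $V_b$. By Lemma 8, every fixed point of $F$ has the colourings $c_0,\dots,c_\ell$.

At a touch or crossing letter, the two positions concerned have different colours, so the flags in the $V_b$ do not change. At a reset of $b$, the flag in $V_b$ is chosen freely. Hence
$$F^{\mathbb C^*}=\prod_{v\in\Gamma}\mathrm{Fl}(\mathbb C^{d_v}),$$
which is connected.

If $F$ had a non-fixed point, the two limit points of its orbit would carry different weights in an equivariant ample line bundle. They would then lie in different components of $F^{\mathbb C^*}$. Therefore $F=F^{\mathbb C^*}$.

*The Euler class.* A subgroup of $B$ acts simply transitively on $C$. So $f^{-1}(C)\cong C\times F$ is a smooth locally closed subvariety of $Y$. Let $\nu$ be its normal bundle, restricted to $F$. By base change and the Thom isomorphism,
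$$\Phi_C(K)=H^*(F,\mathbb Z)/(e(\nu)).$$
The rank of $\nu$ is $\dim Y-\dim F-\dim C$, which is the number of touches. Its total Chern class is $c(TY|_F)/c(TF)$.

The bundle $TY$ is filtered by the relative tangent bundles of the tower, one for each letter. On $F$, the resets contribute exactly $c(TF)$. A touch or crossing letter $I_t=\{j\}$ contributes the line bundle
$$\operatorname{Hom}(E^t_j/E^t_{j-1},\ E^t_{j+1}/E^t_j).$$
The line bundles belonging to one crossing of $b$ and $b'$ are the graded pieces of the trivial bundle $\operatorname{Hom}(V_{b'},V_b)$. Together they contribute 1.

On the factor $\mathrm{Fl}(\mathbb C^{d_v})$, let $h_v$ be the first Chern class of the last quotient line of the flag. If $d_v=2$, the first line has class $-h_v$. So the touch corresponding to an edge $vv'$ contributes $1-h_v-h_{v'}$. Therefore
$$c(\nu)=\prod_{\text{edges }vv'}(1-h_v-h_{v'}),\qquad e(\nu)=\pm e_\Gamma .$$
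Finally, $H^*(F,\mathbb Z)$ is a nonzero free $R_\Gamma$-module. So $\Phi_C(K)$ is a direct sum of at least one copy of $A_\Gamma$. ∎

**Example.** Take four blocks $x_1,y_1,x_2,y_2$ of size 2 and reset them. Touch $x_1y_1$ and $x_2y_2$, cross $y_1x_2$, and then touch $x_1x_2$ and $y_1y_2$. The network is a 4-cycle, and $e_\Gamma=2h_1h_2h_3h_4$. With Proposition 11 below, this recovers Braden's 2-torsion for $GL_8$.

## 5. From intersection forms to intersection cohomology

Let $X=G/P$, and write $IC_C$ for the integral intersection cohomology complex of the closure of a cell $C$. We use the following standard facts.

- **(F1)** If $i:C'\hookrightarrow X$ is a cell other than $C$, then $i^*IC_C$ lies in degrees $<-\dim C'$, and $i^!IC_C$ lies in degrees $>-\dim C'$.
- **(F2)** The stalks and costalks of $IC_C[-\dim C]\otimes\mathbb Q$ lie in even degrees [KL].
- **(F3)** The pullback of $IC_C$ to $G/B$ is a shift of some $IC_w$. So $t_n$ kills the torsion in its stalks and costalks.

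Cells are contractible. We may therefore treat complexes on a cell as complexes of abelian groups, and each is the direct sum of its shifted cohomology groups.

Let $U_k$ be the open union of the cells of dimension at least $k$. Let $i$ be the inclusion of $U_k\setminus U_{k+1}$, which is a disjoint union of cells. Given complexes $K,K'$ on $X$, a morphism $K\to K'$ over $U_{k+1}$ extends to $U_k$ if and only if its image under the boundary map to
$$\operatorname{Hom}(i^*K,\ i^!K'[1]) \tag{5}$$
vanishes. This obstruction is natural in $K$ and $K'$.

**Proposition 11.** *If $K$ is even, then $t_n^{\,n^4}$ kills the torsion of $\Phi_C(K)$ for every cell $C$.*

*Proof.* Put $t=t_n$ and $d=\dim X$. Call a complex *special* if it is a finite direct sum of even shifts of complexes $IC_{C'}[-\dim C']$.

Let $L$ be special. The group $\operatorname{Hom}(i^*K,i^!L[1])$ is a sum of odd cohomology groups of costalks of $L$. The group $\operatorname{Hom}(i^*L,i^!K[1])$ is a sum of groups $\operatorname{Hom}(H^{\rm odd},\mathbb Z)$ and $\operatorname{Ext}^1(H^{\rm even},\mathbb Z)$, formed from stalks of $L$. By (F2) and (F3), $t$ kills both groups. So if $\alpha$ is a morphism $K\to L$ or $L\to K$ over some $U_k$ with $k\le d$, then $t^d\alpha$ extends to $X$.

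We construct $\phi_k\in\operatorname{End}(K)$, for $k=d+1,d,\dots,0$, such that

- $\phi_k$ vanishes on $U_k$, and
- $t^{2d(d+1-k)}\,\mathrm{id}-\phi_k$ factors through a special complex.

Take $\phi_{d+1}=\mathrm{id}$. Since $\phi_{k+1}$ vanishes on $U_{k+1}$, its restriction to $U_k$ factors through $i_*i^*K$. As $K$ is even, $i_*i^*K$ is the restriction to $U_k$ of a special complex $L$ built from $k$-dimensional cells.

Write $\phi_{k+1}|_{U_k}=\beta\alpha$ accordingly. Extend $t^d\alpha$ and $t^d\beta$ to morphisms $\tilde\alpha:K\to L$ and $\tilde\beta:L\to K$ on $X$. Then
$$\phi_k=t^{2d}\phi_{k+1}-\tilde\beta\tilde\alpha$$
has both required properties.

Since $\phi_0=0$, the map $t^{2d(d+1)}\,\mathrm{id}_K$ factors through a special complex $L$. We have $\Phi_C(IC_C)=0$. For $C'\ne C$, (F1) shows that $\Phi_C(IC_{C'})$ is the cohomology of the stalk of $IC_{C'}$ on $C$. So $t$ kills the torsion of $\Phi_C(L)$, and $t^{2d(d+1)+1}$ kills the torsion of $\Phi_C(K)$. Finally, $d\le\binom n2$ gives $2d(d+1)+1\le n^4$. ∎

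**Proof of Theorem 1.** Let $\kappa$ be as in Proposition 4, and let $n$ be large. Combine Lemma 5 and Propositions 9, 10 and 11, using that $t_{n'}\mid t_n$ for $n'\le n$. We obtain:

> If $\Gamma$ has bandwidth at most $\kappa$ and at most $c_\kappa n\log n$ vertices, then $t_n^{\,n^4}$ kills the torsion of $A_\Gamma$.

For (a), apply Proposition 4(a) with $p\le M$ and $m=n^4M$. The network has $O(\log M+\log n)$ vertices. This is at most $c_\kappa n\log n$ if $c$ is small enough and $n$ is large. Hence $p^{n^4M}$ divides $t_n^{\,n^4}$, so $p^M\mid t_n$. Now $t_n$ is the least common multiple of the orders of the torsion classes in the stalks and costalks. So one of these classes has order divisible by $p^M$, and a multiple of it has order $p^M$.

For (b), Proposition 4(b) shows in the same way that $2^m-1$ divides $t_n^{\,n^4}$. ∎

## 6. The upper bound

**Proof of Theorem 2.** Let $n\ge2$ and put $r=2^{\binom n2}$. Call an integer *small* if its absolute value is at most $\exp(r^{O(1)})$. We must show that $t_n$ is small. Since $n!\le r$, it suffices to find, for each $w$, a small positive integer that kills the torsion in the stalks and costalks of $IC_w$.

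Let $f:Y\to G/B$ be the Bott–Samelson resolution attached to a reduced word for $w$, of length $\ell$. Put $K=Rf_*\mathbb Z[\ell]$ and $H=H^*(Y,\mathbb Z)$. The group $H$ is free of rank $2^\ell\le r$.

**Step 1: the endomorphism ring.** Let $A$ be the ring of degree-preserving $H^*(G/B)$-linear endomorphisms of $H$. Over any field, hypercohomology is a fully faithful functor from parity complexes on $G/B$ to graded $H^*(G/B)$-modules [AR, Theorem 4.1].

Since $K[-\ell]$ is even, $\operatorname{End}(K)$ is free and its formation commutes with extension of scalars to fields. It therefore embeds in $\operatorname{End}_{\mathbb Z}(H)$ as a saturated lattice spanning $A_{\mathbb Q}$. Thus $\operatorname{End}(K)=A$.

The standard presentation of $H$ [D] has as a basis the square-free monomials in classes $y_1,\dots,y_\ell$, with relations
$$y_j^2=y_j\sum_{i<j}c_{ij}y_i,\qquad|c_{ij}|\le2.$$
The $n$ standard generators of $H^*(G/B)$ map to linear forms in the $y_j$ with coefficients in $\{0,\pm1\}$. By induction, multiplication by $y_j$ has operator norm at most $3^j$ for the $\ell^1$-norm in this basis. Cramer's rule now shows that $A_{\mathbb Q}$ has a basis of integer matrices with small entries.

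**Step 2: a projector with small denominator.** By the decomposition theorem, some idempotent $\epsilon\in A_{\mathbb Q}$ has image $IC_w\otimes\mathbb Q$. For $\psi\in A_{\mathbb Q}$, let $\chi(\psi)$ be the scalar by which $\psi$ acts on $H^0(Y,\mathbb Q)$. We have $\epsilon A_{\mathbb Q}\epsilon=\mathbb Q\epsilon$ and $\chi(\epsilon)=1$, so $\epsilon\psi\epsilon=\chi(\psi)\epsilon$. Taking traces on $H_{\mathbb Q}$, we see that $\phi=\epsilon$ solves the linear system
$$\operatorname{tr}(\phi\psi)=\operatorname{tr}(\epsilon)\,\chi(\psi)\qquad(\psi\in A_{\mathbb Q}).$$
In the basis from Step 1, this system has small integer coefficients and at most $r^2$ unknowns. So it has a solution $\phi\in A_{\mathbb Q}$ with a small common denominator.

The difference $\phi-\epsilon$ lies in the kernel of the trace form, which is a nilpotent ideal. So the eigenvalues of $\phi$ lie in $\{0,1\}$. The spectral idempotent $\epsilon'$ of $\phi$ for the eigenvalue 1 is congruent to $\epsilon$ modulo this ideal, and is therefore conjugate to $\epsilon$ in $A_{\mathbb Q}$.

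In particular $\epsilon'A_{\mathbb Q}\epsilon'=\mathbb Q\epsilon'$. Hence $\phi\epsilon'=\epsilon'$ and $\phi^r=\epsilon'$. So there is a small positive integer $a$ such that $\theta=a\epsilon'$ lies in $\operatorname{End}(K)$.

**Step 3: comparison with $IC_w$.** Let $i$ be the inclusion of a cell of dimension $k<\ell$. Rationally, $\theta$ factors through $IC_w$. The complexes $i^*K$ and $i^!K$ have free cohomology. By (F1), $i^*\theta$ therefore factors through a complex in degrees $<-k$, and $i^!\theta$ factors through a complex in degrees $>-k$.

Let $\alpha:K\to IC_w$ and $\beta:IC_w\to K$ be defined over $U_{k+1}$. The obstructions (5) for $\alpha\theta$ and $\theta\beta$ each factor through a morphism from a complex in degrees $<-k$ to a complex in degrees $\ge-k$. Such morphisms vanish, so $\alpha\theta$ and $\theta\beta$ extend to $U_k$.

Start from the identification of $K$ with $IC_w$ over $U_\ell$, and repeat this $\ell$ times. We obtain morphisms $IC_w\to K\to IC_w$ whose composite is $a^{2\ell}$ on the open cell. An endomorphism of $IC_w$ is determined by its restriction to that cell, so the composite is $a^{2\ell}$ everywhere.

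The stalks and costalks of $K$ are torsion-free. So the small integer $a^{2\ell}$ kills the torsion in those of $IC_w$. ∎
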